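\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\R{{\mathbb R}}
\def\e{{\varepsilon}}
\def\g{{\gamma}}
\def\a{{\alpha}}
\def\b{{\beta}}
\def\d{{\delta}}
\def\l{{\lambda}}
\def\k{{\kappa}}
\def\s{{\sigma}}
\def\o{{\omega}}
\def\N{{\mathcal N}}
\def\A{{\mathcal A}}
\def\T{{\mathcal T}}
\def\what{\widehat}
\def\Re{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Long-time solutions in finite depth]{Long-time solutions for the gravity water waves system in 2d: finite depth and non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study gravity waves on a two dimensional fluid layer of finite depth. We prove that data of size $\e$ in a Sobolev space of high order, with no decay assumption, generate smooth solutions of size $O(\e)$ up to time $\e^{-8+\g}$, for any $\g>0$. The best lifespan previously known was $\e^{-2}$. Up to the loss $\g$, this is the time scale conjectured by Ifrim and Tataru for one dimensional flows with focusing cubic interactions. The class of data contains the small solitary waves, so the solutions need not decay. The long waves, whose quadratic interactions are resonant, are handled as a single block through the exact conservation of momentum.
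\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
Consider an incompressible, inviscid and irrotational fluid in the region $\{-1<y<h(t,x)\}\subset\R^2$, moving under gravity and without surface tension. The depth and the gravitational constant are normalized to $1$. Let $\Phi$ be the velocity potential, which is harmonic and satisfies $\Phi_y=0$ on the bottom. Let $\phi$ be its trace on the surface, and set $G(h)\phi:=(\Phi_y-h_x\Phi_x)|_{y=h}$. The motion is governed by
\begin{equation}\label{WW}
\left\{\begin{array}{l}
\partial_th=G(h)\phi,\\[4pt]
\partial_t\phi=-h-\dfrac12\phi_x^2+\dfrac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)}.
\end{array}\right.
\end{equation}
The right-hand side depends on $\phi$ only through $\phi_x$. With $D=-i\partial_x$ we have $G(0)=D\tanh D$, so the dispersion relation is
\[
\o(k):=k\,m(k),\qquad m(k):=(\tanh k/k)^{1/2}.
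\]

In infinite depth, and for small localized data, Wu \cite{WuAG} proved almost global existence. Global existence and modified scattering were then established by Ionescu and Pusateri \cite{IP} and by Alazard and Delort \cite{AD}; see also \cite{HIT,ITg}. These proofs rest on pointwise decay at the rate $t^{-1/2}$. Both hypotheses, infinite depth and localization, serve to exclude coherent structures. In finite depth there are solitary waves of arbitrarily small amplitude \cite{FH}. Without localization one also meets envelope solitons, since the modulation equation is focusing for wave numbers above $1.363$ \cite{HO}.

Much less is known for data that are merely of size $\e$ in a Sobolev space. In infinite depth the lifespan $\e^{-2}$ of \cite{HIT} was improved to $\e^{-3}$ in \cite{WuQ,BFP,DIP}, and to $\e^{-4}$ on the line by Zheng \cite{Zheng}. In finite depth the best result is the lifespan $\e^{-2}$ of Harrop-Griffiths, Ifrim and Tataru \cite{HGIT}; see \cite{FM} for a recent account. This is also the time scale on which the KdV approximation is justified \cite{Craig,SW}. In three dimensions dispersion is stronger. Global existence is known there over a flat bottom for localized data \cite{Wang}, and in infinite depth without localization \cite{IPT}.

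Ifrim and Tataru \cite{IT2} conjectured that one dimensional dispersive flows with conservative cubic nonlinearities have solutions on the time scale $\e^{-8}$. They proved this for a class of phase invariant Schr\"odinger equations. In \cite{IPT} this conjecture is singled out as the relevant one for two dimensional gravity waves, and the deep water case is announced as future work. Here we reach this time scale, up to an arbitrarily small loss, in finite depth, where the quadratic terms cannot be removed by a normal form.

\subsection{The main theorem}
We write $\what f(k)=\int e^{-ikx}f(x)\,dx$.

\begin{theo}\label{maintheo}
Let $\g,\k_0\in(0,1)$ and $s_\ast\ge0$. There are $N=N(\g,s_\ast)$ and $\bar\e>0$ such that the following holds. Assume
\begin{equation}\label{data}
\|h_0\|_{H^N(\R)}+\|\partial_x\phi_0\|_{H^N(\R)}\le\e\le\bar\e,\qquad\text{and let}\qquad T_\e:=\e^{-8+\g}.
\end{equation}
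\begin{itemize}
\item[(i)] (Long-time existence) The system \eqref{WW} has a unique solution with data $(h_0,\phi_0)$ and $(h,\phi_x)\in C([0,T_\e];H^{N-2})$. It satisfies
\[
\sup_{t\in[0,T_\e]}\|(h(t),\phi_x(t))\|_{H^{s_\ast}}\lesssim\e.
\]
\item[(ii)] (Conservation of the spectrum) Let $\mathcal U:=h+i\o(|D|)\phi$. For every real $f\in C_c^\infty(\R)$ supported in $\{|k|\ge\k_0\}$,
\[
\sup_{t\in[0,T_\e]}\Big|\int f(k)\big(|\what{\mathcal U}(t,k)|^2-|\what{\mathcal U}(0,k)|^2\big)dk\Big|+\|f(D)\mathcal U\|_{L^6([0,T_\e]\times\R)}^6\lesssim_f\e^{2+\g/4}.
\]
\end{itemize}
\end{theo}

\begin{rem}
A solitary wave of small amplitude $a$ has width $a^{-1/2}$, hence norm $\e\approx a^{3/4}$. The theorem applies to such a wave, to sums of several of them, and to arbitrary Sobolev perturbations of comparable size. It gives existence up to time $a^{-6+3\g/4}$, whereas the KdV time scale is $a^{-3/2}$.
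\end{rem}

\begin{rem}
We do not prove global existence, and we do not claim that the exponent $8$ is optimal. It enters as follows. An envelope soliton of $L^2$ norm $\e$ has $\iint|\mathcal U|^6\approx\e^{10}T$ over a time $T$. Our proof needs this quantity to be small compared to the energy $\e^2$.
\end{rem}

\subsection{Main ideas in the proof}

\subsubsection{The long waves}
Since $\o(k)=k-k^3/6+\dots$, three-wave interactions are resonant at the origin. The solitary waves show that this is a real effect. For them $\int\|h\|_{L^\infty}^2dt\approx\e^{8/3}T$ and $\iint h^6\approx\e^{22/3}T$. Thus neither energy estimates based on pointwise norms, nor the $L^6$ bound expected for cubic problems, can reach the time $T_\e$.

We therefore make no attempt to describe the long waves. The energy bounds them, and we only need to show that they send no energy to high frequencies. For this we use two facts. They are faster than all other waves, and their interactions among themselves conserve the momentum $\int h\phi_x\,dx$ exactly.

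\subsubsection{Intermediate frequencies}
We cut the remaining frequencies into narrow windows. For each window we construct a local conservation law, with cubic and quartic corrections to the density. The cancellations that make these corrections smooth follow from the reversibility of \eqref{WW}, without any computation of symbols. The long waves obey a similar law, whose source contains no interaction between long waves only. Pairing two such laws gives bilinear $L^2$ bounds and $L^6$ bounds.

This use of density-flux identities is due to Ifrim and Tataru \cite{IT1,IT2}, and builds on the interaction Morawetz estimates of \cite{CKSTT,PV}. In our setting the estimates do not close, because the bound above a frequency $\mu$ involves the frequencies above a fixed fraction of $\mu$. However, each such step gains a power of $\e$. Finitely many steps downward prove the space-time bounds. Finitely many steps upward then show that the solution is negligible above a frequency $\e^{-\d_0}$.

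\subsubsection{High frequencies}
Above a frequency $\e^{-\d_1}$ the quasilinear character of \eqref{WW} matters. The waves at these frequencies are very slow, so each of them meets the rest of the solution only once. We exploit this by inserting in the energy a primitive of the momentum density. Its time derivative is minus the momentum flux, which controls the local size of the solution. This produces a dissipative term that absorbs all quartic errors.

The positivity of the momentum flux underlies the Morawetz inequality of Alazard, Ifrim and Tataru \cite{AIT}, and the weight acts like Alinhac's ghost weight \cite{Ali}. The cubic errors are removed by a correction of the energy, in the spirit of \cite{HIT,HGIT}.

\subsubsection{Plan of the paper}
Section \ref{secstrat} states the two main propositions, and Section \ref{secmain} deduces the theorem from them. The local conservation laws are constructed in Section \ref{seclaws}. The two propositions are proved in Sections \ref{secmid} and \ref{sechigh}. Appendix \ref{app} collects the facts that we need about $G(h)$.

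\section{Strategy of the proof}\label{secstrat}

\subsection{Local existence}
We use the standard local theory for small data. See \cite[Theorem 4.16]{Lannes}, and \cite[Theorem 1]{HGIT} for continuation and persistence of regularity.

\begin{pro}\label{prolocal}
There is $\e_\ast>0$ with the following property. Let $N\ge20$, $(h_0,\partial_x\phi_0)\in H^N$ and $\|(h_0,\partial_x\phi_0)\|_{H^{10}}<\e_\ast$. Then \eqref{WW} has a unique maximal solution with $(h,\phi_x)\in C([0,T^\ast);H^{N-2})$. If $T^\ast<\infty$, then $\|(h,\phi_x)\|_{H^{10}}$ reaches $\e_\ast$ on $[0,T^\ast)$.
\end{pro}

\subsection{The equations in diagonal variables}
The function $m$ is smooth and even, and $\o$ is smooth and odd. With $\tau=\tanh k$ one computes
$-4\o^3\o''=(\tau-k(1-\tau^2))^2+4k^2\tau^2(1-\tau^2)$. Hence, for $k>0$,
\begin{equation}\label{omega}
\o'(k)\approx m(k)\approx\langle k\rangle^{-1/2},\qquad1-\o'(k)\approx\min(k,1)^2,\qquad-\o''(k)\approx\min(k,k^{-3/2}).
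\end{equation}
Define the real-valued unknowns $u=(u_+,u_-)$ by
\[
u_\s:=m(D)^{-1/2}h+\s\,m(D)^{1/2}\phi_x,\qquad\s\in\{+,-\}.
\]
The Sobolev norms of $u$ and $(h,\phi_x)$ control each other with the loss of one derivative. The system becomes
\begin{equation}\label{equ}
\partial_tu_\s+i\s\o(D)u_\s=\N_\s(u),\qquad\N(u)=\sum_{n\ge2}\N_n(u,\dots,u),
\end{equation}
with $\N_n$ symmetric and $n$-linear.

A frequency is a point $\xi=(\s,k)\in\Gamma:=\{+,-\}\times\R$. We set $-\xi=(\s,-k)$ and $\o(\xi)=\s\o(k)$. A symbol $a$ on $\Gamma^n$ defines
\[
a[f_1,\dots,f_n](x):=\frac1{(2\pi)^n}\sum_{\s_1,\dots,\s_n}\int a(\xi_1,\dots,\xi_n)\,e^{ix(k_1+\dots+k_n)}\prod_j\what{f_{j,\s_j}}(k_j)\,dk,
\]
and we write $a[f]=a[f,\dots,f]$. The symbol is \emph{even} or \emph{odd} according to its behavior under $(\xi_j)_j\mapsto(-\xi_j)_j$. We also use the components of the velocity on the surface,
\[
B:=\frac{G(h)\phi+h_x\phi_x}{1+h_x^2},\qquad V:=\phi_x-Bh_x.
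\]
The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lemN}
\begin{itemize}
\item[(a)] For $s\ge10$,
$\|\N_n(f_1,\dots,f_n)\|_{H^{s-5}}\le C_s^n\sum_j\|f_j\|_{H^s}\prod_{i\ne j}\|f_i\|_{H^{10}}$.
\item[(b)] The symbols of $\N_n$ are smooth, and each of their derivatives is $O(\langle k\rangle^{Cn})$.
\item[(c)] The symbols of $\N_n$ are odd.
\item[(d)] For all $n$ and $u$, $\sum_\s\s\int u_\s\,\N_{n,\s}(u,\dots,u)\,dx=0$.
\item[(e)] For solutions that are small in $H^{10}$, $\|m(D)^{1/2}u(t)\|_{L^2}\approx\|m(D)^{1/2}u(0)\|_{L^2}$.
\end{itemize}
The functions $B$ and $V$ have expansions in $u$, starting at degree one, which satisfy {\rm(a)} and {\rm(b)}.
\end{lem}

\subsection{The main a priori assumptions}
Fix the absolute constants
\[
n_0:=2\cdot10^4,\qquad R:=100n_0^2.
\]
Choose $\d_1>0$ sufficiently small in terms of $\g$ and $s_\ast$, and set
\begin{equation}\label{param}
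\begin{gathered}
\d_0:=\d_1^3,\qquad p:=\lceil100/\d_1\rceil,\qquad s_1:=20p,\qquad s_2:=2s_1+2+\lceil2n_0/\d_1\rceil,\\
N:=s_2+20+\lceil n_0/\d_0\rceil,\qquad\l_0:=\e^{-\d_0},\qquad\l_1:=\e^{-\d_1},\qquad\l_2:=\l_1^2.
\end{gathered}
\end{equation}
The constant $\bar\e$ is chosen last. In expressions such as $\l_j^C$ or $\mu^C$ the exponent $C$ is always an \emph{absolute} constant. We may therefore assume that
\[
\l_2^C\le\e^{-\g/100},\qquad\l_0^C\le\l_1^{1/100},\qquad\l_0^{2s_1}\le\e^{-\g/100},\qquad s_1\ge s_\ast+1.
\]
Implicit constants may depend on $\g,s_\ast,\k_0$, but not on $\e$ or on time.

Let $\varphi$ be an even cutoff with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $P_{\le\l}=\varphi(D/\l)$ and $P_{>\l}=1-P_{\le\l}$. We work on an interval $[0,T]$, with $T\le T_\e$ and $T<T^\ast$, on which
\begin{equation}\label{apriori}
\|u(t)\|_{H^{s_1}}\le\e^{1/2},\qquad\|P_{>\l_0}u(t)\|_{L^2}\le\e^{60}.
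\end{equation}
All space-time norms refer to $[0,T]\times\R$.

\subsection{The main propositions}

\begin{pro}[Energy estimates at high frequencies]\label{prohigh}
Assume \eqref{data} and \eqref{apriori}. Then, on $[0,T]$,
\[
\|u(t)\|_{H^{s_2}}\lesssim\e^{-4}\l_1^{s_2+2}.
\]
\end{pro}

This bound is large, but it implies that $u$ is very small at frequencies above $\l_1^2$. That is the hypothesis of the second proposition.

\begin{pro}[Control of the intermediate frequencies]\label{promid}
Assume \eqref{data}, \eqref{apriori}, and
\begin{equation}\label{tail}
\sup_{t\in[0,T]}\|P_{>\l_2/R}\,u(t)\|_{H^{s_1}}\le\e^{n_0}.
\end{equation}
Then, on $[0,T]$,
\begin{equation}\label{mid1}
\|P_{>\l_0}P_{\le\l_2}u(t)\|_{L^2}\lesssim\e^{n_0/4-5}.
\end{equation}
Moreover, let $f$ be real and supported in $[\k_0,\l_2]$, with $|f^{(j)}|\lesssim_j1$ for all $j\ge0$. Then
\begin{equation}\label{mid2}
\Big|\int f(k)\big(|\what{u_\s}(t,k)|^2-|\what{u_\s}(0,k)|^2\big)dk\Big|+\|f(D)u_\s\|^6_{L^6_{t,x}}\lesssim\e^{2+\g/3}.
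\end{equation}
\end{pro}

\section{Proof of the main theorem}\label{secmain}

By \eqref{data} and the choice of $N$, the bounds \eqref{apriori} hold strictly at $t=0$. Assume that they hold on $[0,T]$. Proposition \ref{prohigh} gives
\[
\|P_{>\l_2/R}u\|_{H^{s_1}}\lesssim\l_1^{-2(s_2-s_1)}\e^{-4}\l_1^{s_2+2}\le\e^{2n_0-4}.
\]
So \eqref{tail} holds, and Proposition \ref{promid} applies. By \eqref{mid1} and \eqref{tail}, the second bound in \eqref{apriori} improves to $C\e^{n_0/4-5}$. Since $\l_2^{s_1}\le\e^{-4040}$, the same two bounds give $\|P_{>\l_0}u\|_{H^{s_1}}\lesssim\e$.

The frequencies $|k|\le2$ are controlled by Lemma \ref{lemN}(e). For the others we use \eqref{mid2} with
\[
f(k)=\l_0^{-2s_1}\langle k\rangle^{2s_1}\big(\varphi(k/\l_0)-\varphi(k)\big)\mathbf 1_{k>0}.
\]
Altogether,
\[
\|u(t)\|_{H^{s_1}}^2\lesssim\e^2+\|u(0)\|_{H^{s_1}}^2+\l_0^{2s_1}\e^{2+\g/3}\lesssim\e^2.
\]
This improves the first bound in \eqref{apriori}. By continuity and Proposition \ref{prolocal}, the solution and these bounds extend to $[0,T_\e]$, which proves (i). Part (ii) follows from \eqref{mid2}, because $\what{\mathcal U}(k)=m(k)^{1/2}\what{u_\s}(k)$ for $\s=\operatorname{sgn}k$. \qed

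\section{Multilinear expressions and local conservation laws}\label{seclaws}

\subsection{Truncation and admissible symbols}\label{sectrunc}
For $\l\ge R$ let $z:=P_{\le\l}u$. By Lemma \ref{lemN}(e),
\begin{equation}\label{zsize}
\|z\|_{L^2}+\|z\|_{L^\infty}\lesssim\l\e.
\end{equation}
The function $z$ solves a polynomial equation with a small forcing:
\begin{equation}\label{eqz}
\partial_tz_\s+i\s\o(D)z_\s=\sum_{n=2}^{n_0}\N_{n,\s}(z)+F_\s,\qquad\|F\|_{L^2}\lesssim\|P_{>\l/R}u\|_{H^{10}}+\e^{n_0/2},
\end{equation}
and $\what F$ is supported in $|k|\le2n_0\l$. Indeed,
\[
F=P_{\le\l}(\N(u)-\N(z))+P_{\le\l}\sum_{n>n_0}\N_n(z)-P_{>\l}\sum_{n\le n_0}\N_n(z).
\]
The last sum vanishes if $z$ is replaced by $P_{\le\l/R}u$, so the bound follows from Lemma \ref{lemN}(a) and \eqref{apriori}.

We call a symbol of degree $n\le2n_0$ \emph{admissible} if $|\partial^\a a|\lesssim_\a\l^{C(1+|\a|)}$ in the region $|k_j|\lesssim\l$. We use three elementary properties.

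\smallskip
(A1) If the $f_j$ have frequencies $O(\l)$, then $a[f_1,\dots,f_n](x)$ is a finite sum of terms
\[
\int K(y)\prod_jf_{j,\s_j}(x+y_j)\,dy,\qquad|K(y)|\lesssim\l^C\prod_j\langle y_j\rangle^{-100}.
\]

(A2) If $a$ vanishes where a sum of some of the $k_j$ vanishes, then the quotient of $a$ by that sum is admissible.

\smallskip
(A3) If $a$ is symmetric, of degree $n\ge2$, and $\Phi_n:=\sum_j\o(\xi_j)$, then
\[
\partial_ta[z]=(-i\Phi_na)[z]+\sum_{q=2}^{n_0}(\N_qa)[z]+e,\qquad\|e\|_{L^1_x}\lesssim\l^C\e\|F\|_{L^2}.
\]
Here $\N_qa$ is the symmetrized symbol of $n\,a[\N_q(z),z,\dots,z]$. By Lemma \ref{lemN}(c) it is odd if $a$ is even. Its restriction to the hyperplane $H:=\{\sum_jk_j=0\}$ depends only on $a|_H$. If $a$ is the symbol of the momentum density $\sum_\s\s z_\s^2$, then $\N_qa$ vanishes on $H$, by Lemma \ref{lemN}(d).

\subsection{Windows and the basic multilinear estimate}
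In the rest of this section and in Section \ref{secmid} we assume \eqref{tail} and take $\l=\l_2$. Thus $\|F\|_{L^2}\lesssim\e^{n_0/2}$, and the errors $e$ in (A3) satisfy
\[
\|e\|_{L^1_{t,x}}\lesssim\nu:=\e^{n_0/2-8}.
\]
Let $\k_\ast>0$ be a small constant, depending only on $\g$ and $\k_0$, which is fixed in \eqref{kappas}. Set
\[
r:=\l^{-5},\qquad d:=\l^{-1}.
\]
Fix a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\chi(k-j)^2=1$. A \emph{window} is a pair $I=(\s_I,k_I)$ with $k_I\in r\mathbb Z\cap[\k_\ast,3\l]$. There are $O(\l^6)$ windows. We set
\[
z_I:=\chi\big((D-k_I)/r\big)z_{\s_I},\qquad c_I:=\s_I\o'(k_I).
\]
The part of $z$ at frequencies $|k|\ge2\k_\ast$ is a sum of admissible multipliers applied to the $z_I$ and their conjugates.

The \emph{distance} between $(\s,k)$ and $(\s',k')$ is $\big||k|-|k'|\big|$ if $\s=\s'$, and $\infty$ otherwise. Let $Q_I$ be an even admissible multiplier on $\Gamma$ that equals $0$ within distance $d$ of $I$, and $1$ beyond distance $2d$. Write $f^y=f(\cdot+y)$. Our main quantities are
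\begin{align*}
M(\mu)&:=\max_{k_I\ge\mu}\|z_I\|_{L^\infty_tL^2_x}^2,\qquad\qquad L(\mu):=\max_{k_I\ge\mu}\|z_I\|^6_{L^6_{t,x}},\\
X(\mu)&:=L(\mu)+\max_{k_I\ge\mu}\sup_{y}\Big(\|z_I\,(Q_Iz)^y\|^2_{L^2_{t,x}}+\|\partial_x(z_I\overline{z_I^{\,y}})\|^2_{L^2_{t,x}}\Big).
\end{align*}
They are nonincreasing in $\mu$. By \eqref{zsize},
\begin{equation}\label{crude}
M(\mu)\lesssim\l^C\e^2,\qquad X(\mu)\lesssim\l^C\e^4T\le\l^C\e^{-4}.
\end{equation}

We say that a symbol is \emph{$\mu$-active} if, at every point of its support, $|\sum k_j|\le d$ and at least two of the $|k_j|$ are $\ge2\mu$. Let $E\subset\Gamma^4$ be the set where three of the frequencies have modulus $\ge\k_\ast$ and mutual distances $\le6d$.

\begin{lem}\label{lemmulti}
Let $\mu\ge2\k_\ast$, let $a$ be admissible and $\mu$-active, and let $f_1,\dots,f_n$ be translates of $z$. Then
\begin{align}
\|a[f_1,\dots,f_n]\|_{L^\infty_tL^1_x}&\lesssim\l^C\e M(\mu)&&\text{if }n\ge3,\label{multi3}\\
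\|a[f_1,\dots,f_4]\|_{L^1_{t,x}}&\lesssim\l^CX(\mu)&&\text{if }n=4\text{ and }a=0\text{ on }E,\label{multi4}\\
\|a[f_1,\dots,f_n]\|_{L^1_{t,x}}&\lesssim\l^C\big(\e X(\mu)+X(\mu)^{1/2}L(\mu)^{1/2}\big)&&\text{if }n\ge5.\label{multi5}
\end{align}
\end{lem}

\begin{proof}
After a decomposition into $O(\l^C)$ terms and a relabeling, we may assume that the first two factors lie in windows $I_1,I_2$ with centers $\ge2\mu-r$. Then \eqref{multi3} follows from (A1) and \eqref{zsize}. Write $Q_j=Q_{I_j}$.

Let $n=4$. Insert $1=Q_1+(1-Q_1)$ and $1=Q_2+(1-Q_2)$ on both the third and the fourth factor, and expand. Suppose that in a given term one of these two factors carries $Q_1$ and the other carries $Q_2$. Then we pair them with $I_1$ and $I_2$ respectively, and use Cauchy--Schwarz. In all other terms, either both factors are within $2d$ of the same $I_j$, or one factor is within $2d$ of both $I_1$ and $I_2$. These terms are supported in $E$, so they vanish.

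Let $n\ge5$. Split each remaining factor into a \emph{far} part, carrying $Q_1Q_2$, and a \emph{near} part. Decompose the near parts into windows; their centers are $\ge\mu$. A product of three window factors has $L^2_{t,x}$ norm at most $L(\mu)^{1/2}$. Factors that are not used below are estimated in $L^\infty$ by \eqref{zsize}.
\begin{itemize}
\item If there are at least two far factors, we pair them with $I_1$ and $I_2$. At least one factor is left over, and we obtain $\l^C\e X(\mu)$.
\item If there is exactly one far factor, we pair it with $I_1$ and group three other window factors. This gives $\l^C(X(\mu)L(\mu))^{1/2}$.
\item If there is none and $n\ge6$, we obtain $\l^CL(\mu)$, and $L\le(XL)^{1/2}$.
\item If there is none and $n=5$, then two of the windows are at distance $\ge3d$. Otherwise five frequencies of nearly the same modulus $\ge\mu$ would have a sum of size $\le d$. We pair these two windows and group the other three. \qedhere
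\end{itemize}
\end{proof}

\subsection{Local conservation laws}
We identify a density with its symmetric symbol. The next lemma treats the windows and the long waves at the same time.

\begin{lem}\label{lemlaw}
Let $\mu\ge2R\k_\ast$, and let $\rho^{(2)}$ be one of the densities
\begin{itemize}
\item[(W)] $\Re\big(\overline{z_I}\,g(D)z_I\big)$, where $k_I\ge\mu$ and $g$ is real and admissible;
\item[(L)] $\sum_\s\s\,(P_{\le2\mu}z_\s)^2$.
\end{itemize}
There are $\rho=\rho^{(2)}+\rho^{(3)}+\rho^{(4)}$ and $j=\sum_{n=2}^{n_0+3}j^{(n)}$, where $\rho^{(n)}$ and $j^{(n)}$ are $n$-linear in $z$ with admissible symbols, such that $\partial_t\rho+\partial_xj=S$ and
\begin{equation}\label{lawest}
\|\rho-\rho^{(2)}\|_{L^\infty_tL^1_x}\lesssim\l^C\e M(\mu/R),\qquad\|S\|_{L^1_{t,x}}\lesssim\l^C\big(X(\mu/R)+\nu\big).
\end{equation}
The symbol of $j^{(2)}$ is $\rho^{(2)}\Phi_2/(k_1+k_2)$. In case {\rm(W)}, all these symbols are supported in $\{\max_j|k_j|\ge\mu/(8n_0)\}$.
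\end{lem}

\begin{proof}
The symbol $\rho^{(2)}$ is even and supported in $\{\s_1=\s_2\}$, so $j^{(2)}$ is admissible. Given a symbol $b$ on $H$, let
\[
b^\sharp(\xi):=b(\pi\xi)\,\varphi\big(\textstyle\sum_jk_j/r\big),
\]
where $\pi$ subtracts from each $k_j$ the mean of the $k_j$. This extension preserves symmetry, parity and admissibility. For $n\ge3$ let $\b_n:=\sum_{q<n}\N_{n-q+1}\rho^{(q)}$, where $\rho^{(q)}=0$ for $q\ge5$. By (A3), the term of degree $n$ in $\partial_t\rho$ has symbol
\[
b_n=-i\Phi_n\rho^{(n)}+\b_n.
\]

In case (L), the momentum identity in (A3) allows us to subtract $\sum_\s\s z_\s^2$ from $\rho^{(2)}$ when we compute $(\N_q\rho^{(2)})|_H$. The difference is supported on $H$ in $|k|\ge\mu$. Hence, in both cases, $(\N_q\rho^{(2)})|_H$ is supported where $\max_j|k_j|\ge\mu/2$. This is the step that eliminates the interactions between long waves.

\smallskip
\emph{Step 1: the cubic correction.} We claim that $\b_3/\Phi_3$ is admissible on $H$. Order the frequencies so that $|k_1|\ge|k_2|\ge|k_3|$. On the support, $|k_2|\ge\mu/4$, and $k_1,k_2$ have opposite signs. If $\s_1\ne\s_2$, then $|\Phi_3|\ge|\o(k_1)|\gtrsim1$. If $\s_1=\s_2$, then $\Phi_3=k_3\Psi$, where
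\[
\Psi=\int_0^1\big[\s_3\o'(tk_3)-\s_1\o'(k_1+tk_3)\big]dt.
\]
By \eqref{omega},
\[
|\Psi|\ge\int_0^1\big[\o'(t|k_3|)-\o'(|k_2|+t|k_3|)\big]dt\gtrsim\l^{-2}.
\]
It remains to check that $\b_3=0$ when $\s_1=\s_2$ and $k_3=0$. At such a point the map $\xi\mapsto-\xi$ exchanges $\xi_1$ and $\xi_2$ and fixes $\xi_3$. Since $\b_3$ is symmetric and odd, it vanishes there. The claim follows from (A2). We set
\[
\rho^{(3)}:=\big(\b_3/(i\Phi_3)\big)^\sharp.
\]
This symbol is even, so $\b_4$ is odd. Moreover $b_3=0$ on $H$.

\smallskip
\emph{Step 2: the quartic correction.} Let $\Theta$ be a symmetric, even, admissible cutoff on $H$. We take it equal to $1$ where three frequencies have modulus $\ge\k_\ast/2$ and mutual distances $\le7d$, and supported in the set defined in the same way by $\k_\ast/4$ and $8d$. We claim that $\Theta\b_4/\Phi_4$ is admissible. Let $\s$ be the branch of the three frequencies, and let $k+O(d)$ be their modulus.

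If the three have the same sign, then the fourth has modulus $3k+O(d)$. So $|\Phi_4|\ge3\o(k)-\o(3k)-O(d)\gtrsim1$. Otherwise all four have modulus $k+O(d)$, with two of each sign. If the fourth lies on the other branch, then $|\Phi_4|=2\o(k)+O(d)\gtrsim1$.

In the remaining case all four lie on the branch $\s$, and we may assume $k_1,k_3>0>k_2,k_4$. Put $\eta=k_1+k_2$ and $\zeta=k_1+k_4$. Then
\[
\Phi_4=\s\eta\zeta\int_0^1\!\!\int_0^1\o''(k_1-s\eta-t\zeta)\,ds\,dt,
\]
and the integral has modulus $\gtrsim\l^{-2}$. On $\{\eta=0\}$ and on $\{\zeta=0\}$ the map $\xi\mapsto-\xi$ permutes the four frequencies. So the odd symmetric symbol $\b_4$ vanishes on both sets, and it is divisible by $\eta\zeta$. This proves the claim. We set
\[
\rho^{(4)}:=\big(\Theta\b_4/(i\Phi_4)\big)^\sharp,
\]
so that $b_4=(1-\Theta)\b_4$ on $H$.

\smallskip
\emph{Step 3: flux and source.} For $n\ge3$ define
\[
j^{(n)}:=\frac{(b_n|_H)^\sharp-b_n}{i(k_1+\dots+k_n)},\qquad S:=\sum_{n\ge4}(b_n|_H)^\sharp[z]+e,
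\]
where $e$ collects the errors in (A3). The symbols $j^{(n)}$ are admissible by (A2), and $\partial_t\rho+\partial_xj=S$.

Applying $\N_q$ replaces one frequency by $q$ frequencies with the same sum. It follows that $\rho^{(3)}$, $\rho^{(4)}$ and $(b_n|_H)^\sharp$ are supported where $\max|k_j|\ge\mu/(8n_0)$. In case (W) the same holds for $b_n$ off $H$, hence for $j^{(n)}$. Near $H$, one large frequency forces a second one. Thus $\rho^{(3)}$, $\rho^{(4)}$ and $(b_n|_H)^\sharp$ are $(\mu/R)$-active. Finally $(b_4|_H)^\sharp$ vanishes on $E$. Lemma \ref{lemmulti} now gives \eqref{lawest}.
\end{proof}

\section{Proof of Proposition \ref{promid}: interaction estimates}\label{secmid}

Let $c_0\in(0,1/2)$ be a small absolute constant. Fix $\mu$ and $\k$ with
\begin{equation}\label{mukappa}
2R\k_\ast\le\k\le c_0\min(\mu,1).
\end{equation}
We abbreviate $M'=M(\mu/R)$, $L'=L(\mu/R)$ and $X'=X(\mu/R)$.

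\subsection{The interaction identity}
Let $(\rho,j,S)$ be a law of type (W) for a window $I$ with $k_I\ge\mu$. Let $(\tilde\rho,\tilde j,\tilde S)$ be a law of either type, given by Lemma \ref{lemlaw} with $\k$ in place of $\mu$. For $y\in\R$,
\[
\frac d{dt}\iint_{x>x'}\rho(x)\tilde\rho^y(x')\,dx\,dx'=\int\big(j\tilde\rho^y-\rho\tilde j^y\big)dx+\iint_{x>x'}\big(S(x)\tilde\rho^y(x')+\rho(x)\tilde S^y(x')\big)dx\,dx'.
\]
We integrate in time, using \eqref{lawest} and the bounds
\[
\|\rho\|_{L^\infty_tL^1_x}\lesssim\l^CM',\qquad\|\tilde\rho\|_{L^\infty_tL^1_x}\lesssim\l^C\e^2.
\]
Consider the terms of degree $\ge5$ in $\int(j\tilde\rho^y-\rho\tilde j^y)dx$. They are unchanged if their symbols are multiplied by $\varphi(\sum k_j/r)$. By the last assertion of Lemma \ref{lemlaw} they are then $(\mu/R)$-active, so \eqref{multi5} applies. We conclude that
\begin{equation}\label{inter}
\sup_y\Big|\int_0^T\!\!\int\big(j^{(2)}\tilde\rho^{(2),y}-\rho^{(2)}\tilde j^{(2),y}\big)dx\,dt\Big|\lesssim\l^C\mathcal E,
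\end{equation}
where
\[
\mathcal E:=\e^2M'+M'X(\k/R)+\e X'+(X'L')^{1/2}+\nu.
\]

\subsection{Bilinear and $L^6$ bounds}
Denote by $\eta_1,\eta_2$ the frequencies of the two copies of $z_I$ in $\Re(\overline{z_I}g(D)z_I)$, the second copy being conjugated. The density has symbol $(g(\eta_1)+g(\eta_2))/2$. The flux has the additional factor
\[
c_{12}:=\s_I\int_0^1\o'(\eta_2+t(\eta_1-\eta_2))\,dt.
\]
We use the following observation several times. A symbol with bounded derivatives that vanishes at the center of a box of side $O(r)$, once cut off smoothly to that box, has a kernel with $L^1$ norm $O(r)$.

\subsubsection{Two separated windows}
Let $I'$ be a window with $k_{I'}\ge\k$, at distance $\ge d/2$ from $I$. By \eqref{omega}, $|c_I-c_{I'}|\gtrsim\l^{-5/2}\gg r$. Take $\rho^{(2)}=|z_I|^2$ and $\tilde\rho^{(2)}=|z_{I'}|^2$. By the observation and Cauchy--Schwarz, the integral in \eqref{inter} equals
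\[
(c_I-c_{I'})\|z_Iz_{I'}^y\|_{L^2_{t,x}}^2+O\Big(r\sup_{y'}\|z_Iz_{I'}^{y'}\|^2_{L^2_{t,x}}\Big).
\]
Taking the supremum in $y$ and absorbing the error, we get $\sup_y\|z_Iz_{I'}^y\|_{L^2_{t,x}}^2\lesssim\l^C\mathcal E$.

\subsubsection{A window and the long waves}
Let $\ell_\s=P_{\le2\k}z_\s$. Take $\rho^{(2)}=|z_I|^2$ and $\tilde\rho^{(2)}=\sum_\s\s\ell_\s^2$. For both signs $\s$, the flux of $\s\ell_\s^2$ is a quadratic expression in $\ell_\s$ with symbol $(\o(k_1)+\o(k_2))/(k_1+k_2)$. On $|k_j|\le4\k$ this is $1$ plus a symbol whose kernel has $L^1$ norm at most $C\k^2$. So the integral in \eqref{inter} equals
\[
-\sum_\s(1-\s c_I)\|z_I\ell_\s^y\|^2_{L^2_{t,x}}+O\Big((r+\k^2)\sup_{y',\s}\|z_I\ell_\s^{y'}\|^2_{L^2_{t,x}}\Big),
\]
with an absolute constant in the error term. By \eqref{omega}, $1-|c_I|\approx\min(k_I,1)^2$. The error can therefore be absorbed if $c_0$ is small, and $\sup_y\|z_I\ell_\s^y\|_{L^2_{t,x}}^2\lesssim\l^C\mathcal E$.

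The function $Q_Iz$ is the sum of $\ell$ and of admissible multipliers applied to the $z_{I'}$ above and their conjugates. Hence
\begin{equation}\label{bil1}
\sup_y\|z_I(Q_Iz)^y\|_{L^2_{t,x}}^2\lesssim\l^C\mathcal E.
\end{equation}

\subsubsection{A window and itself}
Apply \eqref{inter} to two laws of the window $I$, first with $(g,\tilde g)=(1,k-k_I)$ and then with $(g,\tilde g)=(k-k_I,1)$, and subtract. Let $\eta_3,\eta_4$ be the frequencies in the second density, so that $\eta_1-\eta_2=\eta_4-\eta_3$. The resulting quartic form has symbol
\[
-(c_{12}-c_{34})\,\frac{\eta_1+\eta_2-\eta_3-\eta_4}2=-\s_I(\eta_1-\eta_4)^2\int_0^1\!\!\int_0^1\o''\big(\eta_3+s(\eta_2-\eta_3)+t(\eta_1-\eta_2)\big)ds\,dt.
\]
Since $\eta_1-\eta_4=\eta_2-\eta_3$, the factor $(\eta_1-\eta_4)^2$ corresponds to one derivative on the product of the first and fourth factors, and one on the product of the second and third. By the observation, the form equals
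\[
-\s_I\o''(k_I)\|\partial_x(z_I\overline{z_I^{\,y}})\|_{L^2_{t,x}}^2+O\Big(r\sup_{y'}\|\partial_x(z_I\overline{z_I^{\,y'}})\|_{L^2_{t,x}}^2\Big).
\]
As $|\o''(k_I)|\gtrsim\l^{-3/2}\gg r$, we obtain
\begin{equation}\label{bil2}
\sup_y\|\partial_x(z_I\overline{z_I^{\,y}})\|^2_{L^2_{t,x}}\lesssim\l^C\mathcal E.
\end{equation}

\subsubsection{The $L^6$ norm}
We apply the Gagliardo--Nirenberg inequality $\int f^3\lesssim\|f\|_{L^1}^{5/3}\|f_x\|_{L^2}^{4/3}$ to $f=|z_I|^2$, and then H\"older's inequality in time. This gives $L'\lesssim(M'^5T)^{1/3}X'^{2/3}$. By \eqref{crude} and $T\le\e^{-8+\g}$ we have $M'^4T\lesssim\l^C\e^\g$. This is the point that dictates the value of $T_\e$. Young's inequality yields
\[
L'+(X'L')^{1/2}\lesssim\l^C\big[(\e^\g M')^{1/3}X'^{2/3}+(\e^\g M')^{1/6}X'^{5/6}\big]\lesssim\l^C\big[\e^{\g/2}M'+\e^{\g/10}X'\big].
\]
Together with \eqref{bil1} and \eqref{bil2}, this proves that, under \eqref{mukappa},
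\begin{equation}\label{rec1}
X(\mu)\lesssim\l^C\Big[\e^{\g/2}M(\mu/R)+\e^{\g/10}X(\mu/R)+M(\mu/R)X(\k/R)+\nu\Big].
\end{equation}
Integrating the law of Lemma \ref{lemlaw} in space and time also gives, for $k_I\ge\mu\ge2R\k_\ast$,
\begin{equation}\label{rec2}
\Big|\Big[\int\overline{z_I}\,g(D)z_I\,dx\Big]_0^t\Big|\lesssim\l^C\big[\e M(\mu/R)+X(\mu/R)+\nu\big].
\end{equation}

\subsection{The two iterations}
Set
\begin{equation}\label{kappas}
\k_1:=c_0\k_0/R,\qquad J:=\lceil140/\g\rceil,\qquad\k_\ast:=\k_1(c_0/R)^{J+1}.
\end{equation}

\emph{Step 1: downward.} For $\mu\le1$ take $\k=c_0\mu$ in \eqref{rec1}. By \eqref{crude},
\[
X(\mu)\le C\l^C\e^{2+\g/2}+\e^{\g/20}X(c_0\mu/R).
\]
We use this $J$ times, starting from $\mu=\k_1$, and bound the last term by \eqref{crude}. The result is
\begin{equation}\label{Xbound}
X(\k_1)\lesssim\l^C\e^{2+\g/2}.
\end{equation}
Now insert \eqref{Xbound} in \eqref{rec2}, with $\mu=\k_0/2$ and $g=f$, and sum over the windows. This gives the first bound in \eqref{mid2}. The $L^6$ bound follows directly from \eqref{Xbound}.

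\smallskip
\emph{Step 2: upward.} Let $\mu\ge\l_0^{1/2}$ and take $\k=c_0$. By \eqref{Xbound}, $X(\k/R)\le\e^2$. By \eqref{data} and the choice of $N$, $\|z_I(0)\|_{L^2}^2\le\nu$ whenever $k_I\ge\mu$. Let $Z:=X+\e^{\g/4}M$. Then \eqref{rec1}, and \eqref{rec2} with $g=1$, give
\[
Z(\mu)\le\e^{\g/20}Z(\mu/R)+C\l^C\nu.
\]
We use this $\lceil20n_0/\g\rceil$ times, starting from $\mu=\l_0/2$. All the frequencies involved stay above $\l_0^{1/2}$ if $\e$ is small. Since $Z(1)\lesssim1$, we find $M(\l_0/2)\lesssim\l^C\e^{-\g/4}\nu$. Summing over the windows proves \eqref{mid1}. \qed

\section{Proof of Proposition \ref{prohigh}: energy estimates}\label{sechigh}

In this section we use Section \ref{sectrunc} with $\l=R\l_0$, and we write $s=s_2$. Interpolating the two bounds in \eqref{apriori} gives
\begin{equation}\label{uz}
\|u-z\|_{H^{50}}+\|F\|_{L^2}\lesssim\e^{30}.
\end{equation}

\subsection{The weight}
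Let $W=\l^{C_1}$, where $C_1$ is a large absolute constant. Define
\[
K(x):=W^{-1}\langle x/W\rangle^{-2},\qquad w:=K*|z|^2.
\]
The function $w$ measures the local size of the solution. It satisfies $w\lesssim\l^2\e^2$ and $w(x+y)\lesssim\langle y\rangle^2w(x)$. Since $z$ has frequencies $O(\l)$, we also have $|z(x+y)|\lesssim\l^C\langle y\rangle w(x)^{1/2}$. By (A1), admissible expressions therefore obey
\begin{equation}\label{local}
|a[z]|\lesssim\l^Cw^{1/2}\quad\text{in degree one},\qquad|a[z]|\lesssim\l^Cw\quad\text{in degree at least two}.
\end{equation}

\begin{lem}\label{lemweight}
There is a real function $\theta(t,x)$, with spatial frequencies $O(\l)$, such that $|\theta-1|\le\e^{1/2}$ and
\begin{equation}\label{theta}
\theta_t\le-\e^{-1}\l^{-C}w+\e^{20},\qquad|\theta_t|+|\theta_x|\lesssim\e^{-1}\l^Cw+\e^{20}.
\end{equation}
\end{lem}

\begin{proof}
Let $\rho=\sum_\s\s z_\s^2$ be the momentum density. By (A2), (A3) and \eqref{uz},
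\[
\partial_t\rho+\partial_x\sum_{n=2}^{n_0+1}j^{(n)}=e,\qquad\|e\|_{L^1_x}\lesssim\e^{30},
\]
where the $j^{(n)}$ are admissible. On both branches the symbol of $j^{(2)}$ is $(\o(k_1)+\o(k_2))/(k_1+k_2)$, which equals $\o'(k_1)>0$ on $H$. By (A2),
\[
j^{(2)}=|\o'(D)^{1/2}z|^2+\partial_xa[z]
\]
for some admissible $a$.

We have $K(x+y)\lesssim\langle y\rangle^2K(x)$ and $|K'|\lesssim K/W$. With (A1) this gives, for an exponent $C$ independent of $C_1$,
\[
w\lesssim\l^CK*|\o'(D)^{1/2}z|^2,\qquad|K*\partial_xa[z]|\lesssim\l^CW^{-1}w,\qquad\sum_{n\ge3}|K*j^{(n)}|\lesssim\l^C\e w.
\]
For $C_1$ large it follows that $\l^{-C}w\le K*\sum_nj^{(n)}\lesssim\l^Cw$. We set
\[
\theta(t,x):=1+\e^{-1}\int_{-\infty}^x(K*\rho)(t,x')\,dx'.
\]
Then $\theta_t=-\e^{-1}K*\sum_nj^{(n)}+O(\e^{29})$ and $\theta_x=\e^{-1}K*\rho$. The lemma follows, using \eqref{zsize} for the bound on $\theta-1$.
\end{proof}

\subsection{The equation at a high frequency}
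Fix a dyadic number $\mu\ge\l_1/64$. Since $h$ and $\phi$ are real, we only consider positive frequencies. Let $\Pi_j$ be a smooth multiplier equal to $1$ on $[4^{-j}\mu,4^j\mu]$ and supported in $[4^{-j}\mu/2,\,2\cdot4^j\mu]$. Let $\Lambda:=D^{1/2}\Pi_5$. A function is called \emph{negligible} if its $L^2$ norm is $O(\vartheta_\mu)$, where
\[
\vartheta_\mu:=\mu^{-s-p/2}\|u\|_{H^s}.
\]
Any error of size $\mu^{C-p-s}\|u\|_{H^s}$ is negligible.

Let $\mathfrak a:=1+B_t+VB_x$ be the Taylor coefficient, and consider the functions
\[
B,\qquad V,\qquad\a:=\sqrt{\mathfrak a},\qquad b:=(\partial_t+V\partial_x)\log\a-V_x.
\]
By Lemma \ref{lemN} they are power series in $u$, with smooth symbols, which lose at most $20$ derivatives. From now on these four letters denote their projections $P_{\le\sqrt\mu}$. By \eqref{apriori}, the projection changes them, as well as $B_t$ and $\a_t$, by $O(\mu^{-p})$ in $W^{2,\infty}$.

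The linear parts of $V$ and $\a$ are $\phi_x$ and $\frac12\partial_x^2m(D)^2h$. So the linear part of each $\b\in\{V_x,\a_x,b\}$ is an $x$-derivative. We truncate the series at degree $n_0$, replace $u$ by $z$ using \eqref{uz}, and apply \eqref{local}. This gives
\begin{equation}\label{coef}
\b=\partial_x\ell_\b[z]+O(\l^Cw+\e^{30}),\qquad|V|+|\a-1|+|\b|\lesssim\l^Cw^{1/2}+\e^{30},
\end{equation}
where $\ell_\b$ is an admissible symbol of degree one.

Set $h'=\Pi_4h$ and $\phi'=\Pi_4\phi$, and let $\psi':=\phi'-Bh'$ be the good unknown. Define
\[
U=U^\mu=(U_+,U_-),\qquad U_\pm:=\Pi_2(\a h'\pm i\Lambda\psi'),\qquad\mathbb J:=\operatorname{diag}(1,-1).
\]

\begin{lem}\label{lemU}
We have
\begin{equation}\label{eqU}
\partial_tU+V\partial_xU+i\mathbb J\a\Lambda U=\A U+\mathcal F,
\end{equation}
where $\Pi_1\mathcal F$ is negligible. The operator $\A$ is a combination, with constant matrix coefficients, of $b$, $[\Lambda,\a]$ and $[V,\Lambda]\partial_xD^{-1/2}$.
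\end{lem}

\begin{proof}
Let $\tilde u=P_{\le\mu^{1/10}}u$. By \eqref{apriori}, $\|u-\tilde u\|_{H^{20}}\lesssim\mu^{2-2p}$. Lemma \ref{lemN}(a) gives
\[
\|\N(u)-\N(\tilde u)-d\N(\tilde u)(u-\tilde u)\|_{H^{s-5}}\lesssim\|u-\tilde u\|_{H^{10}}\|u\|_{H^s}\lesssim\mu^{-p}\|u\|_{H^s}.
\]
In the series for $\Pi_3\N(\tilde u)$ and for $\Pi_3d\N(\tilde u)(u-\tilde u-\Pi_4u)$, only terms of degree $n\gtrsim\mu^{9/10}$ are nonzero, by support considerations. By Lemma \ref{lemN}(a) their sum is $O(\mu^{-p-s}\|u\|_{H^s})$. Thus $(h',\phi')$ solves the linearization of \eqref{WW} at $\tilde u$, with residuals $\mathcal R_1,\mathcal R_2$ such that $\|\Pi_3\mathcal R_j\|_{L^2}\lesssim\mu^{C-p-s}\|u\|_{H^s}$.

Denote by $\tilde h,\tilde B,\tilde V$ the quantities associated with $\tilde u$. By the shape derivative formula \eqref{shape}, the linearized system is
\begin{align*}
\partial_th'&=G(\tilde h)(\phi'-\tilde Bh')-\partial_x(\tilde Vh')+\mathcal R_1,\\
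\partial_t\phi'-\tilde B\,\partial_th'&=-h'-\tilde V(\phi'_x-\tilde Bh'_x)+\mathcal R_2-\tilde B\mathcal R_1.
\end{align*}
We replace $\tilde B,\tilde V$ by $B,V$, from which they differ by $O(\mu^{-p})$ in $W^{2,\infty}$. Next we replace $G(\tilde h)$ by $D=\Lambda^2$, using Lemma \ref{lemsmooth}. Multiplication by $B$, $V$ or $\a$ moves frequencies by $O(\sqrt\mu)$ only. With $D_t=\partial_t+V\partial_x$ we obtain
\[
D_th'+V_xh'=\Lambda^2\psi',\qquad D_t\psi'=-\a^2h',
\]
up to errors whose $\Pi_2$ projections are $O(\mu^{C-p-s}\|u\|_{H^s})$. Hence $Y_1=\a h'$ and $Y_2=\Lambda\psi'$ satisfy
\[
D_tY_1=\a\Lambda Y_2+bY_1,\qquad D_tY_2=-\a\Lambda Y_1-[\Lambda,\a]Y_1+[V,\Lambda]\partial_xD^{-1/2}Y_2,
\]
up to errors whose $\Pi_1$ projections are negligible. This is \eqref{eqU}.
\end{proof}

\subsection{The energy}
Let $\sum_\mu\chi_\mu=1$ be a dyadic partition of unity on $(0,\infty)$, with $\chi_\mu$ supported in $[\mu/2,2\mu]$. Set $U^\chi:=\chi_\mu(D)U$.

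\begin{lem}\label{lemenergy}
There is a function $E_\mu(t)$ such that $\big|E_\mu-\|U^\chi\|_{L^2}^2\big|\lesssim\e^{1/2}\|U\|_{L^2}^2$ and
\begin{equation}\label{dE}
\frac{dE_\mu}{dt}+\e^{-1}\l^{-C}\!\int w|U^\chi|^2\lesssim\l^C\big(1+\e^{-1}\mu^{-1/2}\big)\!\int w|U|^2+\e^{15}\|U\|_{L^2}^2+\vartheta_\mu\|U\|_{L^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $v$ be a positive combination of $1$, $w^{1/2}$ and $w$. We write $A=O(v)$ if the operator $A$ has a kernel bounded by a constant times $v(x)\mu\langle\mu(x-y)\rangle^{-n}$, for a large fixed $n$. Since $v(x)\lesssim\langle x-y\rangle^2v(y)$, the following rules hold:
\[
|\langle Af,g\rangle|\lesssim\int v(|f|^2+|g|^2),\qquad O(v)O(v')=O(vv'),\qquad[A,\b]=O(\mu^{-1}vv')\ \text{ if }|\b_x|\le v'.
\]
For example, $\Lambda=O(\mu^{1/2})$. We call an operator \emph{acceptable} if it is
\[
O\big(\l^C(1+\e^{-1}\mu^{-1/2})w+\e^{15}\big).
\]
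Such operators contribute to the right-hand side of \eqref{dE}. All the quadratic forms below involve only frequencies in $[\mu/4,4\mu]$. Hence $\mathcal F$ contributes $O(\vartheta_\mu\|U\|_{L^2})$, and we omit it.

\smallskip
\emph{Step 1: the weighted energy.} The function $U^\chi$ solves \eqref{eqU} with $\A U$ replaced by $\A'U$, where
\[
\A'=\chi_\mu\A+[V,\chi_\mu]\partial_x+i\mathbb J[\a,\chi_\mu]\Lambda.
\]
Therefore
\[
\frac d{dt}\int\theta|U^\chi|^2=\int\big(\theta_t+(\theta V)_x\big)|U^\chi|^2+\langle i\mathbb J[\Lambda,\theta\a]U^\chi,U^\chi\rangle+2\Re\langle\theta\A'U,U^\chi\rangle.
\]
By \eqref{theta}, the term with $\theta_t$ gives the good term in \eqref{dE}. The terms $\theta_xV$ and $[\Lambda,\theta]\a$ are acceptable, by \eqref{theta} and \eqref{coef}. What remains is $\Re\langle\theta\T U,U^\chi\rangle$, with
\[
\T=V_x\chi_\mu+i\mathbb J[\Lambda,\a]\chi_\mu+2\A'.
\]
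This is a sum of operators of the form
\[
f\longmapsto\iint e^{ix(k+q)}\tau(q,k)\what\b(q)\what f(k)\,dq\,dk,\qquad\b\in\{V_x,\a_x,b\}.
\]
The matrices $\tau$ satisfy $|\partial^j\tau|\lesssim\mu^{-|j|}$, and may be cut off to $k\in[\mu/3,3\mu]$, $|q|\le\mu/10$. Such an operator is $O(v)$ whenever $|\b|\le v$. By \eqref{coef}, $\T$ is therefore the sum of an acceptable operator and of an operator $\T_1$ that is linear in $z$:
\[
(\T_1f)_\iota=\sum_{\s,\iota'}\iint e^{ix(k+q)}\,iq\,\tau_{\iota\iota'}(\s,q,k)\,\what{z_\s}(q)\what{f_{\iota'}}(k)\,dq\,dk,\qquad\iota,\iota'\in\{+,-\}.
\]
For $|q|\lesssim\l$ its symbols satisfy $|\partial_q^i\partial_k^j\tau_{\iota\iota'}|\lesssim\l^{C(1+i)}\mu^{-j}$.

\smallskip
\emph{Step 2: the cubic correction.} Let $\mathcal S=\mathcal S[z]$ be the operator defined like $\T_1$, with $iq\tau_{\iota\iota'}$ replaced by
\[
\frac{q\,\tau_{\iota\iota'}(\s,q,k)}{\s\o(q)-\iota\sqrt{k+q}+\iota'\sqrt k}.
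\]
If $\iota=\iota'$, the denominator equals
\[
q\Big(\s m(q)-\frac{\iota}{\sqrt{k+q}+\sqrt k}\Big).
\]
The factor $q$ cancels, and the bracket has modulus $\gtrsim\l^{-1/2}$ because $\mu\gg\l$. If $\iota\ne\iota'$, the denominator has modulus $\approx\mu^{1/2}$. It follows that $\mathcal S$ and $[\partial_x,\mathcal S]$ are $O(\l^Cw^{1/2})$. It also follows that $[\Lambda,\mathcal S]$ and the off-diagonal part of $\mathcal S$ are $O(\mu^{-1/2}\l^Cw^{1/2})$. By construction, \eqref{eqz}, \eqref{uz} and \eqref{local},
\begin{equation}\label{homol}
\partial_t\mathcal S+i[\mathbb J\Lambda,\mathcal S]=-\T_1+O\big(\l^C(w+\e^{30})\big).
\end{equation}
We define
\[
E_\mu:=\int\theta|U^\chi|^2+\Re\langle\theta\mathcal SU,U^\chi\rangle.
\]
The bound on $E_\mu-\|U^\chi\|^2_{L^2}$ is immediate. With $\a_1=\a-1$, the time derivative of the correction is
\[
\Re\langle(\theta\,\partial_t\mathcal S+i\theta[\mathbb J\Lambda,\mathcal S]+\mathcal B)U,U^\chi\rangle+\Re\langle\theta\mathcal SU,\A'U\rangle,
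\]
where
\[
\mathcal B=\theta_t\mathcal S+i\mathbb J[\Lambda,\theta]\mathcal S+(\theta V)_x\mathcal S+\theta[V\partial_x,\mathcal S]+i\big(\mathbb J\Lambda\a_1\theta\mathcal S-\theta\mathcal S\mathbb J\a_1\Lambda\big)+\theta\mathcal S\A.
\]
By \eqref{homol}, the first two terms cancel $\T_1$ up to an acceptable error. We check that the others are acceptable.

The first three terms of $\mathcal B$ are acceptable by \eqref{theta} and \eqref{coef}, since $\mathcal S=O(\l^C\e)$. The terms with $\A$ and $\A'$ are products of two operators that are $O(\l^Cw^{1/2}+\e^{30})$. The transport term is covered by the commutator rule, since
\[
[V\partial_x,\mathcal S]=V[\partial_x,\mathcal S]+[V,\mathcal S\partial_x]+\mathcal SV_x.
\]
In the term with $\a_1$, the off-diagonal part of $\mathcal S$ gains $\mu^{-1/2}$, which compensates for $\Lambda$. The diagonal part commutes with $\mathbb J$, and for it we write
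\[
\Lambda\a_1\theta\mathcal S-\theta\mathcal S\a_1\Lambda=[\Lambda,\a_1\theta]\mathcal S+\a_1\theta[\Lambda,\mathcal S]+\theta[\a_1,\mathcal S]\Lambda.
\]
Each of these three terms is acceptable. This proves \eqref{dE}.
\end{proof}

\subsection{Summation}
The coefficients $\a,B$ attached to comparable values of $\mu$ differ by $O(\mu^{-p})$. So, for dyadic $\mu\ge\l_1$,
\begin{equation}\label{neigh}
U^\mu=\Pi_2\sum_{\mu/64\le\mu'\le64\mu}\chi_{\mu'}U^{\mu'}+\text{negligible}.
\end{equation}
The operator $\Pi_2$ is bounded on $L^2(w\,dx)$. Conversely, we can recover $h$ and $\phi$ from $U^\mu$. Indeed $\Pi_1\a^{-1}(1-\Pi_2)$ has norm $O(\mu^{-p})$ on $L^2$, because $\a^{-1}\in W^{p,\infty}$. This yields
\begin{equation}\label{recover}
\|\chi_\mu u\|_{L^2}\lesssim\mu\big(\|U^\mu\|_{L^2}+\vartheta_\mu\big),\qquad\|U^\mu\|_{L^2}\lesssim\mu\|\Pi_4u\|_{L^2}.
\end{equation}
Define
\[
\Sigma:=\l_1^{2s+4}+\sum_{\mu\ge\l_1}\mu^{2s+2}\|\chi_\mu U^\mu\|^2_{L^2},\qquad\mathbf E:=\l_1^{2s+4}+\sum_{\mu\ge\l_1}\mu^{2s+2}E_\mu.
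\]
The terms with $\mu'<\l_1$ in \eqref{neigh} contribute $O(\l_1^{2s+4})$ to all the sums, since $\|u\|_{L^2}\le1$. Also $\sum_{\mu\ge\l_1}\mu^{2s+2}\vartheta_\mu^2\lesssim\e^{80}\|u\|_{H^s}^2$. From \eqref{neigh}, \eqref{recover} and Lemma \ref{lemenergy} we deduce
\[
\|u\|_{H^s}^2+\sum_{\mu\ge\l_1}\mu^{2s+2}\|U^\mu\|_{L^2}^2\lesssim\Sigma\approx\mathbf E.
\]

Now multiply \eqref{dE} by $\mu^{2s+2}$ and sum over $\mu\ge\l_1$. By the choice of the parameters,
\[
\l^C\big(1+\e^{-1}\l_1^{-1/2}\big)\ll\e^{-1}\l^{-C}.
\]
In view of \eqref{neigh}, the terms $\int w|U^\mu|^2$ are therefore absorbed by the good terms on the left. We are left with
\[
\frac{d\mathbf E}{dt}\lesssim\e^{10}\,\mathbf E+\l_1^{2s+4}.
\]
We have $\mathbf E(0)\lesssim\l_1^{2s+4}$ and $T\le\e^{-8}$. Gronwall's inequality gives $\mathbf E\lesssim\e^{-8}\l_1^{2s+4}$, which proves Proposition \ref{prohigh}. \qed

\appendix
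\section{Supporting material}\label{app}

We recall the shape derivative formula \cite[Theorem 3.21]{Lannes}:
\begin{equation}\label{shape}
d_hG(h)\phi\cdot h'=-G(h)(Bh')-\partial_x(Vh').
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemN}]
(a) Flatten the domain by $y=\zeta+(1+\zeta)h(x)$, with $\zeta\in(-1,0)$. The potential then solves $\operatorname{div}((1+\mathcal Q)\nabla\Phi)=0$. The matrix $\mathcal Q$ is a convergent power series in $(h,h_x)$ without constant term, with coefficients polynomial in $\zeta$. Moreover $G(h)\phi$ is the conormal derivative of $\Phi$ at $\zeta=0$.

Let $\Phi_0$ be the potential for $h=0$; then $\|\nabla\Phi_0\|_{H^s}\lesssim\|\phi_x\|_{H^s}$. Let $\mathcal K\mathbf f=\nabla\Psi$, where $\operatorname{div}(\nabla\Psi+\mathbf f)=0$ in the strip, $\Psi=0$ on the top, and $(\nabla\Psi+\mathbf f)\cdot e_\zeta=0$ on the bottom. The operator $\mathcal K$ is bounded on $H^s$ of the strip, and
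\[
\nabla\Phi=\sum_{j\ge0}(\mathcal K\mathcal Q)^j\nabla\Phi_0.
\]
The part of degree $n$ is a sum of at most $C^n$ compositions of $\mathcal K$ with multiplications. The tame product estimate and the trace theorem give (a) for $G(h)\phi$, hence for $B$, $V$ and $\N$.

(b) Following Craig and Sulem \cite{CS}, expand in powers of $h$ the identity
\[
G(h)\big[e^{ikx}\cosh(k(1+h))\big]=D\big[e^{ikx}\sinh(k(1+h))\big].
\]
By induction, each Taylor coefficient of $G(h)\phi$ is a finite sum of compositions of $D$, $\tanh D$ and multiplications by $h$, applied to $\phi_x$. The symbols of $\N_n$ are thus polynomials in the $k_j$, and in the values of $\tanh$ and $m^{\pm1/2}$ at partial sums of the $k_j$.

(c) The system is invariant under $(h,\phi)(t,x)\mapsto(h,-\phi)(-t,-x)$. This transformation sends $u_\s(t,x)$ to $u_\s(-t,-x)$. So $\N$ anticommutes with the reflection $x\mapsto-x$.

(d) This is the conservation of the momentum $\int h\phi_x\,dx=\frac14\sum_\s\s\int u_\s^2\,dx$, written for each degree of homogeneity.

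(e) The energy $\frac12\int(h^2+\phi\,G(h)\phi)\,dx$ is conserved. By the Dirichlet principle in the flattened domain, it is comparable to $\|h\|_{L^2}^2+\|m(D)\phi_x\|_{L^2}^2=\frac12\|m(D)^{1/2}u\|_{L^2}^2$.
\end{proof}

The last lemma expresses the well-known fact that, for a one dimensional interface, $G(h)$ equals $|D|$ up to a smoothing operator.

\begin{lem}\label{lemsmooth}
If $\|h\|_{H^{p+10}}$ is small enough, then $G(h)-|D|$ is bounded from $L^2$ to $H^p$, uniformly in $h$.
\end{lem}

\begin{proof}
The claim is clear for $G(0)-|D|$. Map the fluid domain conformally onto $\R\times(-1,0)$, and let $A(x)$ be the image of the point $(x,h(x))$. By \cite[Section 2.3]{HGIT}, $A'-1$ is small in $H^{p+9}$. Conformal invariance gives
\[
G(h)\phi=\partial_x\big[(\mathcal H(\phi\circ A^{-1}))\circ A\big],\qquad\mathcal H:=-i\tanh D.
\]
Up to a constant factor, the kernel of $\mathcal H$ is $1/\sinh(\frac\pi2(x-y))$. Hence $G(h)-G(0)$ is a constant times $\partial_x$ composed with the operator whose kernel is
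\[
\frac{A'(y)}{\sinh\frac\pi2(A(x)-A(y))}-\frac1{\sinh\frac\pi2(x-y)}.
\]
The singularities on the diagonal cancel. This kernel and its first $p+1$ derivatives in $x$ are $O(e^{-|x-y|})$, and Schur's test concludes the proof.
\end{proof}

\end{document}
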